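\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sw}{\mathcal{S}_{weak}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title[A sharp criterion for $a$-contraction]{A sharp criterion for $a$-contraction, and non-uniqueness at its boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{Mathematics Subject Classification}. 35A02, 35B35, 35L65, 35L67}
\thanks{\textit{Key words and phrases}. Conservation law, Relative entropy, Intermediate shock, Contraction, Non-uniqueness}

\begin{document}
\begin{abstract}
Faile recently gave a sufficient condition and a weaker necessary condition for the small shocks of an intermediate family to be local attractors for $a$-contraction. We show that the sufficient condition is equivalent to a much stronger property: contraction, at a rate proportional to the shock strength, against every entropy solution with strong traces whose values lie in a fixed ball. We also give an exact criterion for shocks of any strength. We then show that the condition cannot be relaxed to the semidefinite one, even if only uniqueness is wanted. There is a smooth strictly hyperbolic system with a convex entropy, satisfying the semidefinite condition, for which arbitrarily weak Lax shocks are not unique among entropy solutions that are uniformly close to the shock and continuous on each side of it.
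\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\mathcal V\subset\R^n$ be open and convex. We study shocks of the strictly hyperbolic system
\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,\qquad t>0,\ x\in\R,
\end{equation}
with $f\in C^4(\mathcal V;\R^n)$. We fix an entropy $\eta\in C^3(\mathcal V)$ with $\nabla^2\eta>0$ and with flux $q$, so that $\nabla q=\nabla\eta\,f'$. Solutions are required to satisfy
\begin{equation}\label{eq:ent}
\eta(u)_t+q(u)_x\le0
\end{equation}
in the sense of distributions, up to the initial time.

The relative entropy method of Dafermos and DiPerna \cite{Daf,DiP} was extended to shocks, by means of shifts and weights, in \cite{Leg,LV,KV}. For the first and last families the resulting theory of $a$-contraction is well developed. Small shocks are treated in \cite{GKV}, with quantitative dissipation in \cite{CFK}, and these estimates give weak-BV stability for $2\times2$ systems \cite{CKV,CFK}. Less is known for intermediate families. Serre and Vasseur treated the contact discontinuity of gas dynamics \cite{SVa} and rich systems \cite{SVb}. Kang and Vasseur \cite{KV} found obstructions to contraction against large perturbations. The recent viscous result \cite{KMV} for general systems is also restricted to extremal shocks. The work closest to ours is that of Faile \cite{Fai}, which we describe after fixing notation.

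\begin{definition}
A bounded function $u$ on $[0,T)\times\R$ has strong traces if for every Lipschitz curve $h$ there are bounded functions $u_\pm(t)$ such that, for all $T'<T$,
\[
\lim_{\delta\to0}\int_0^{T'}\operatorname*{ess\,sup}_{0<y<\delta}|u(t,h(t)\pm y)-u_\pm(t)|\,dt=0 .
\]
We write $\Sw$ for the class of bounded weak solutions of \eqref{eq:cl}, \eqref{eq:ent} with strong traces, on any time interval $[0,T)$.
\end{definition}

A triple $(u_-,u_+,\sigma)$ is a \emph{Rankine--Hugoniot triple} if $f(u_+)-f(u_-)=\sigma(u_+-u_-)$. It is \emph{entropic} if
\[
\mathcal E:=q(u_+)-q(u_-)-\sigma(\eta(u_+)-\eta(u_-))\le0 .
\]
Fix such a triple $(u_L,u_R,\sigma)$ of strength $s=|u_R-u_L|>0$. Let $\bar u(x)$ equal $u_L$ for $x<0$ and $u_R$ for $x>0$. Put
\begin{align*}
\eta(u|v)&=\eta(u)-\eta(v)-\nabla\eta(v)(u-v),\\
q(u;v)&=q(u)-q(v)-\nabla\eta(v)(f(u)-f(v)).
\end{align*}
Given a weight $a>0$ and a shift $h$, the distance from $u$ to the shock is measured by
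\[
E(t)=a\int_{-\infty}^{h(t)}\eta(u|u_L)\,dx+\int_{h(t)}^\infty\eta(u|u_R)\,dx .
\]

\begin{definition}
The shock is \emph{$a$-contractive in $\mathcal U\subset\mathcal V$ with rate $\kappa\ge0$} if the following holds. For every $u\in\Sw$ with values in $\mathcal U$ and initial datum $u_0\in\bar u+L^2$, there is a Lipschitz $h$ with $h(0)=0$ such that, for a.e.\ $t$,
\begin{equation}\label{eq:contr}
E(t)+\kappa\int_0^t\big(|u_--u_L|^2+|u_+-u_R|^2\big)\,dt'\le E(0).
\end{equation}
\end{definition}

Let the $i$th family be genuinely nonlinear at a state $u_*$. Let $\lambda$ be its eigenvalue and $r$ its unit eigenvector, oriented by $\nabla\lambda\cdot r>0$. Then $\ell=r^t\nabla^2\eta$ is a left eigenvector. At $u_*$ define
\[
V=\ker\ell,\qquad P(w)=w^t\nabla^2\eta\,(f'-\lambda I)w,\qquad Q(w)=\ell f''(w,w).
\]
The space $V$ is spanned by the other eigenvectors. On $V$ the form $P$ is definite if the family is extremal, and takes both signs otherwise.

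Faile \cite{Fai} proves that if $Q-CP$ is negative definite on $V$, then each weak $i$-shock issuing from $u_*$ is a \emph{local attractor} with weight $1+Cs$. This means that $E$ decreases, provided the solution is known in advance to carry a curve whose traces stay within a distance $\epsilon(s)$ of $u_L$ and $u_R$. Conversely, if these shocks are local attractors for a $C^1$ family of weights with $a(0)=1$, then $Q-a'(0)P$ is negative semidefinite on $V$.

Our first theorem removes the assumption that such a curve exists, makes $\epsilon$ independent of $s$, and has a converse with no assumption on the weights.

\begin{theorem}\label{thm:small}
Let the $i$th family be genuinely nonlinear at $u_*$. The following are equivalent.
\begin{enumerate}[(i)]
\item $Q(w)<0$ for every $w\in V\setminus\{0\}$ with $P(w)=0$.
\item There are $C\in\R$ and $\epsilon,\kappa>0$ such that every entropic $i$-shock with end states in $B_\epsilon(u_*)$ is $(1+Cs)$-contractive in $B_\epsilon(u_*)$ with rate $\kappa s$.
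\item There are $\kappa>0$, entropic $i$-shocks $(u_L^k,u_R^k)\to(u_*,u_*)$ of strengths $s_k$, and numbers $a_k,\epsilon_k>0$, such that the $k$th shock is $a_k$-contractive in $B_{\epsilon_k}(u_L^k)\cup B_{\epsilon_k}(u_R^k)$ with rate $\kappa s_k$.
\end{enumerate}
In (ii) one may take any $C$ for which $Q-CP$ is negative definite on $V$. Moreover, with $K$ independent of the shock and of $u$,
\begin{equation}\label{eq:stab}
\begin{aligned}
\norm{u(t)-\bar u(\cdot-h(t))}_{L^2}&\le K\norm{u_0-\bar u}_{L^2},\\
|h(t)-\sigma t|&\le K\sqrt{t/s}\,\norm{u_0-\bar u}_{L^2}.
\end{aligned}
\end{equation}
\end{theorem}

In particular, under (i) these shocks are unique among solutions in $\Sw$ with values in $B_\epsilon(u_*)$. The perturbation may be much larger than the shock and may have infinite variation. Condition (i) contains no free constant, and it is void for extremal families. For the $3\times3$ example of \cite[Section 5]{Fai} one has $P=2w_1^2-2w_3^2$ and $Q=-2w_1^2+4\alpha w_1w_3-6w_3^2$ on $V$, so (i) holds exactly when $|\alpha|<2$.

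There is a similar criterion at every strength. For $j=L,R$ put $P_j(w)=w^t\nabla^2\eta(u_j)(f'(u_j)-\sigma I)w$, and let
\[
\mathcal T=\{(w_-,w_+):(f'(u_R)-\sigma I)w_+-(f'(u_L)-\sigma I)w_-\in\R\,(u_R-u_L)\}.
\]

\begin{theorem}\label{thm:large}
Let $(u_L,u_R,\sigma)$ be a Rankine--Hugoniot triple with $\mathcal E<0$, and suppose that $\sigma$ is not an eigenvalue of $f'(u_R)$. The following are equivalent.
\begin{enumerate}[(i)]
\item No nonzero $(w_-,w_+)\in\mathcal T$ satisfies $P_L(w_-)\le0\le P_R(w_+)$.
\item For some $a,\epsilon,\kappa>0$ the shock is $a$-contractive in $B_\epsilon(u_L)\cup B_\epsilon(u_R)$ with rate $\kappa$.
\end{enumerate}
\end{theorem}

Condition (i) says that no linearized perturbation feeds entropy into both sides of the shock at once. The idea of testing local attraction on the Hessian of the dissipation is due to Serre and Vasseur, see \cite{SVb}.

One would like to go further. Small Lax shocks are stable under small BV perturbations with no algebraic condition, so one might hope that the condition in Theorem \ref{thm:small} only reflects the method, and that weak shocks are always unique in $\Sw$ among solutions of small oscillation. Our last theorem shows that this is false.

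\begin{theorem}\label{thm:nonunique}
There is a $C^\infty$ strictly hyperbolic system on a ball around $0\in\R^{30}$, with an entropy satisfying $\nabla^2\eta>0$, which has the following properties. Its $28$th family is genuinely nonlinear, and for this family $Q=0$ on $V$ at every state. Moreover:
\begin{enumerate}[(a)]
\item There is a sequence of stationary entropic Lax $28$-shocks whose end states tend to $0$, each with the following property. For every $\epsilon>0$ there is $u\in\Sw$ on $[0,1)\times\R$ with
\[
u_0=\bar u,\qquad \norm{u-\bar u}_{L^\infty}\le\epsilon,
\]
which is continuous up to the boundary on each side of $x=0$, and such that $u(t)$ is not a translate of $\bar u$ for $t$ in a nonempty open set.
\item There is a second smooth system, whose flux and entropy have the same Taylor series at $0$, for which all entropic $28$-shocks near $0$ are $1$-contractive with rate $0$ in a fixed neighborhood of $0$.
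\end{enumerate}
\end{theorem}

Thus the necessary condition of \cite{Fai}, which holds here with $a'(0)=0$, does not even imply uniqueness. By (b), contraction with rate $0$ cannot be characterized by any condition on the Taylor series of $(f,\eta)$ at $u_*$. In this sense the positive rate in Theorem \ref{thm:small} is needed for an equivalence.

Two recent non-uniqueness results in one dimension should be compared with Theorem \ref{thm:nonunique}. Chen, Vasseur and Yu \cite{CVY} construct continuous solutions, but without a convex entropy condition. Krupa \cite{Kru} constructs entropy solutions of a $p$-system, and these fail to have strong traces. Our solutions have strong traces, satisfy \eqref{eq:ent}, and have arbitrarily small oscillation. On the other hand our system is artificial and its other families are not genuinely nonlinear. We do not decide uniqueness for physical systems, such as magnetohydrodynamics, at states where condition (i) of Theorem \ref{thm:small} fails.

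The mechanism is as follows. A wave crossing the shock gains a little energy. A weak, rapidly oscillating wave of another family acts as a Bragg mirror and sends it back. An intermediate shock can be crossed in both directions, so repeated reflection gives an arbitrarily large gain. This amplifier lets us run an iteration in the style of Nash \cite{Nash} on the Rankine--Hugoniot conditions. The reflection is a resonant three-wave interaction in the sense of \cite{MR,JMR}, and its envelope equations are the coupled-wave equations of optics \cite{KS}.

\section{Preliminaries}
For a triple $(u_-,u_+,\sigma')$ define the dissipation
\[
D_a=\big(q(u_+;u_R)-\sigma'\eta(u_+|u_R)\big)-a\big(q(u_-;u_L)-\sigma'\eta(u_-|u_L)\big).
\]
We use the following standard facts about solutions with strong traces.

\begin{lemma}[\cite{LV,KV}]\label{lem:LV}
Let $u\in\Sw$ take values in a compact set $\mathcal K\subset\mathcal V$.
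\begin{enumerate}[(a)]
\item For every Lipschitz $h$ and a.e.\ $t$, $(u_-,u_+,\dot h)$ is an entropic Rankine--Hugoniot triple.
\item If $u_0\in\bar u+L^2$ and $h(0)=0$, then $E(t)\le E(0)+\int_0^tD_a(u_-,u_+,\dot h)\,dt'$ for a.e.\ $t$.
\item For every continuous $\mathsf v:\mathcal K\to\R$ there is a Lipschitz $h$ with $h(0)=0$ such that $\dot h$ lies between $\mathsf v(u_-)$ and $\mathsf v(u_+)$ for a.e.\ $t$.
\end{enumerate}
\end{lemma}

The curve in (c) is a limit of solutions of $\dot h_k=\int_0^1\mathsf v(u(t,h_k+y/k))\,dy$. The next lemma is a quantitative form of the necessity argument of \cite{KV,Fai}.

\begin{lemma}\label{lem:nec}
Suppose that $(u_L,u_R,\sigma)$ has $\mathcal E<0$ and is $a$-contractive in $B_\epsilon(u_L)\cup B_\epsilon(u_R)$ with rate $\kappa$. Then every Rankine--Hugoniot triple close enough to it satisfies
\[
D_a(u_-,u_+,\sigma')\le-\kappa\big(|u_--u_L|^2+|u_+-u_R|^2\big).
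\]
\end{lemma}
\begin{proof}
A nearby triple is entropic. Take $u_0=u_-$ on $(-1,0)$, $u_0=u_+$ on $(0,1)$ and $u_0=\bar u$ for $|x|>2$, interpolated smoothly along segments. For a short time there is a solution, with values in the two balls, which is classical apart from the jump $(u_-,u_+)$ on $x=\sigma't$. For the shift $\sigma't$ we have $E(t)=E(0)+tD_a$.

Let $h$ be any other Lipschitz shift with $h(0)=0$. For small $t$ it stays in the region where $u\in\{u_-,u_+\}$. Since $a\eta(u_-|u_L)<\eta(u_-|u_R)$ and $\eta(u_+|u_R)<a\eta(u_+|u_L)$, replacing $\sigma't$ by $h(t)$ does not decrease $E(t)$. It does not decrease the integrand in \eqref{eq:contr} either. So \eqref{eq:contr} gives the claim.
\end{proof}

We also need two classical facts on real quadratic forms $q_1,q_2$ on a finite dimensional space. Finsler's lemma \cite{Fin} states that if $q_1<0$ on $\{q_2=0\}\setminus\{0\}$, then $q_1-Cq_2$ is negative definite for some $C\in\R$. Yuan's lemma \cite{Yuan} states that if $\max(q_1,q_2)\ge0$ everywhere, then some convex combination of $q_1$ and $q_2$ is positive semidefinite.

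Finally, we parametrize small discontinuities by their midpoint and signed strength. For $u_\pm$ near $u_*$, the matrix $\int_0^1f'(u_-+t(u_+-u_-))\,dt$ has one simple eigenvalue near $\lambda(u_*)$. This eigenvalue and its unit eigenvector near $r(u_*)$ are $C^3$ symmetric functions of $(u_-,u_+)$. By the implicit function theorem, the $i$-discontinuities near $u_*$, together with the trivial triples $(m,m,\lambda(m))$, are exactly the triples
\begin{equation}\label{eq:param}
u_\pm=m\mp\tfrac\tau2\,\hat r(m,\tau),\qquad \sigma'=\hat\sigma(m,\tau),
\end{equation}
with $X=(m,\tau)$ near $(u_*,0)$. Here $\hat r,\hat\sigma$ are $C^3$ and even in $\tau$, $|\hat r|=1$, $\hat r(m,0)=r(m)$ and $\hat\sigma(m,0)=\lambda(m)$.

\section{Computing the dissipation of small shocks}
Let the fixed shock correspond to $Y=(\bar m,s)$ in \eqref{eq:param}. Write
\[
w=m-\bar m=\alpha\,r(u_*)+w_\perp,\qquad w_\perp\in V.
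\]
Differentiating $f'r=\lambda r$ gives
\begin{equation}\label{eq:lf}
\ell f''(r,\cdot)=(\ell r)\nabla\lambda ,
\end{equation}
so $\gamma:=Q(r(u_*))>0$. In this section $o(1)$ denotes a quantity that tends to $0$ as $X,Y\to(u_*,0)$, independently of $a$. The point of the following expansion is that no relation between $|X-Y|$ and $s$ is assumed.

\begin{prop}\label{prop:exp}
We have $\mathcal E(X)=-\frac1{12}(\gamma+o(1))\tau^3$. For $\tau\ge0$ and $s>0$,
\begin{equation}\label{eq:exp}
\begin{aligned}
D_a(X)={}&\frac s2\big(Q(w_\perp)-\gamma\alpha^2\big)-\frac{a-1}2P(w_\perp)
-\frac{\gamma+o(1)}{24}(\tau-s)^2(2\tau+s)\\
&+o(1)\,(s+|a-1|)\,|X-Y|^2 .
\end{aligned}
\end{equation}
\end{prop}
\begin{proof}
Let $\psi(u)=\nabla\eta(u)u-\eta(u)$ and $j=f(u_\pm)-\sigma'u_\pm$. Define two maps into $\R^{n+1}$ by
\[
\mathbf J(X)=(j,\sigma'),\qquad
\mathbf N(X)=\big(\nabla\eta(u_+)-\nabla\eta(u_-),\ \psi(u_+)-\psi(u_-)\big).
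\]
Then $\mathbf J$ is $C^3$ and even in $\tau$, while $\mathbf N$ is $C^2$ and odd in $\tau$. From $(f'(u_\pm)-\sigma'I)\,du_\pm=dj+u_\pm\,d\sigma'$ we get
\[
d\big(q(u_\pm)-\sigma'\eta(u_\pm)\big)=\nabla\eta(u_\pm)\,dj+\psi(u_\pm)\,d\sigma',
\]
and so $d\mathcal E=\mathbf N\cdot d\mathbf J$. Expanding the relative quantities shows that $D_1(X)-\mathcal E(X)+\mathbf N(Y)\cdot\mathbf J(X)$ does not depend on $X$. Hence
\begin{equation}\label{eq:dD}
dD_1=\big(\mathbf N(X)-\mathbf N(Y)\big)\cdot d\mathbf J(X),\qquad D_1(Y)=0 .
\end{equation}

Put $\nu(m)=-\partial_\tau\mathbf N(m,0)=(\ell(m),\ell(m)m)$ and
\[
\mathbf J_0(m)=\mathbf J(m,0)=(f(m)-\lambda(m)m,\ \lambda(m)).
\]
Direct differentiation gives $\nu\cdot\mathbf J_0'=0$. Differentiating this identity and using \eqref{eq:lf}, we find at $u_*$
\begin{equation}\label{eq:mm}
\begin{aligned}
-(\nu'w)\cdot(\mathbf J_0'w)=\nu\cdot\mathbf J_0''(w,w)
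&=\ell f''(w,w)-2(\nabla\lambda\cdot w)(\ell w)\\
&=Q(w_\perp)-\gamma\alpha^2 .
\end{aligned}
\end{equation}
Also $\nu(m)\cdot\mathbf J(m,\tau)=\frac12\ell(m)(f(u_+)+f(u_-))$, so $\nu\cdot\partial_\tau^2\mathbf J=\gamma/4$ at $(u_*,0)$. Since $\mathbf J$ is even in $\tau$,
\begin{equation}\label{eq:tt}
\partial_\tau\mathbf J(m,t)=t\big(\partial_\tau^2\mathbf J(u_*,0)+o(1)\big).
\end{equation}
Thus $\partial_\tau\mathcal E=-\frac14(\gamma+o(1))\tau^2$, which proves the first claim.

We integrate \eqref{eq:dD} first in $m$, at $\tau=s$, and then in $\tau$. Because $\mathbf N(\cdot,0)=0$, for $0\le\theta\le1$ we have
\[
\mathbf N(\bar m+\theta w,s)-\mathbf N(\bar m,s)=-s\theta\big(\nu'(u_*)w+o(1)|w|\big).
\]
With \eqref{eq:mm} this gives
\[
D_1(m,s)=\tfrac s2\big(Q(w_\perp)-\gamma\alpha^2\big)+o(1)s|w|^2 .
\]
For $t$ between $s$ and $\tau$ we have $\mathbf N(m,t)-\mathbf N(\bar m,s)=-(t-s)(\nu(u_*)+o(1))+O(s|w|)$. By \eqref{eq:tt},
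\[
\partial_\tau D_1(m,t)=-\tfrac14(\gamma+o(1))\,t(t-s)+O(st|w|).
\]
The function $t(t-s)$ has one sign on the interval of integration, and $\int_s^\tau t(t-s)\,dt=\frac16(\tau-s)^2(2\tau+s)$. The last term contributes $O((\tau+s)s|w||\tau-s|)=o(1)s|X-Y|^2$. This proves \eqref{eq:exp} for $a=1$.

It remains to expand $D_a-D_1=-(a-1)\big(q(u_-;u_L)-\sigma'\eta(u_-|u_L)\big)$. By Taylor's formula the bracket equals $\frac12P(u_--u_L)+o(1)|u_--u_L|^2$. We have $u_--u_L=w+\frac12(\tau-s)r(u_*)+o(1)|X-Y|$, and $r(u_*)$ lies in the kernel of the symmetric matrix defining $P$. So the bracket is $\frac12P(w_\perp)+o(1)|X-Y|^2$.
\end{proof}

For Burgers' equation and $a=1$ all the errors vanish, and
\begin{equation}\label{eq:burgers}
D_1=-\tfrac s2(m-\bar m)^2-\tfrac1{24}(\tau-s)^2(2\tau+s).
\end{equation}

\section{Proof of the contraction theorems}
\begin{proof}[Proof of Theorem \ref{thm:small}]
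(i)$\Rightarrow$(ii). By Finsler's lemma, $Q-CP$ is negative definite on $V$ for some $C$. Take any such $C$ and let $a=1+Cs$. By Proposition \ref{prop:exp}, a triple \eqref{eq:param} is entropic exactly when $\tau\ge0$, and then $2\tau+s\ge s$. So \eqref{eq:exp} gives $\epsilon,\kappa_0>0$ such that $D_a(X)\le-\kappa_0s|X-Y|^2$ whenever $X,Y$ are entropic and all four states lie in $B_{2\epsilon}(u_*)$. The parametrization \eqref{eq:param} is Lipschitz, so for some $\kappa>0$
\begin{equation}\label{eq:point}
D_a\le-\kappa s\big(|u_--u_L|^2+|u_+-u_R|^2+|\sigma'-\sigma|^2\big).
\end{equation}

Let $u\in\Sw$ take values in $B_\epsilon(u_*)$, and let $h$ be given by Lemma \ref{lem:LV}(c) with $\mathsf v=\lambda$. At a.e.\ time one of two things happens. If $u_-=u_+$, then $\dot h=\lambda(u_\pm)$. If $u_-\ne u_+$, then $(u_-,u_+,\dot h)$ is an entropic discontinuity with speed close to $\lambda(u_*)$, so it belongs to the $i$th family when $\epsilon$ is small. In both cases the triple has the form \eqref{eq:param} with $\tau\ge0$, and \eqref{eq:point} applies. Lemma \ref{lem:LV}(b) now gives \eqref{eq:contr}, together with $\kappa s\int_0^t|\dot h-\sigma|^2\,dt'\le E(0)$. Since $\eta(u|v)$ is comparable to $|u-v|^2$ on the ball, \eqref{eq:stab} follows.

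(ii)$\Rightarrow$(iii) is immediate.

(iii)$\Rightarrow$(i). If $P$ is definite on $V$ there is nothing to prove, so assume that it takes both signs. Let $(\bar m_k,s_k)$ be the parameters of the $k$th shock, which has $\mathcal E<0$ for large $k$. Put $C_k=(a_k-1)/s_k$. For a unit vector $w\in V$, apply Lemma \ref{lem:nec} to $X=(\bar m_k+tw,s_k)$ with $t$ small. Here $|u_--u_L^k|^2+|u_+-u_R^k|^2\ge2t^2$, so \eqref{eq:exp} gives
\[
Q(w)-C_kP(w)\le-4\kappa+o(1)(1+|C_k|)\qquad(k\to\infty).
\]
Using one $w$ with $P(w)>0$ and one with $P(w)<0$, we see that $C_k$ is bounded. Any limit point $C$ satisfies $Q(w)-CP(w)\le-4\kappa$ for all unit $w\in V$. This implies (i).
\end{proof}

Estimate \eqref{eq:point} involves only the traces, so it also contains the sufficient condition of \cite{Fai}. The last step, with $\kappa=0$, shows that for an intermediate family the semidefinite condition is necessary for some $C$, whatever the weights $a_k$ are.

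\begin{proof}[Proof of Theorem \ref{thm:large}]
Condition (i) is equivalent to the existence of $a>0$ such that
\begin{equation}\label{eq:def}
P_R(w_+)-aP_L(w_-)<0\quad\text{on }\mathcal T\setminus\{0\}.
\end{equation}
Indeed, \eqref{eq:def} clearly implies (i). Conversely, (i) gives $\max(P_L(w_-),-P_R(w_+))\ge\delta|w|^2$ on $\mathcal T$ for some $\delta>0$. Apply Yuan's lemma after subtracting $\delta|w|^2$ from both forms. Some convex combination of $P_L(w_-)$ and $-P_R(w_+)$ is then positive definite, and we may perturb it so that both coefficients are positive.

Since $f'(u_R)-\sigma I$ is invertible, the Rankine--Hugoniot triples near the fixed one form a manifold. As $u_L\neq u_R$, its tangent space projects isomorphically onto $\mathcal T$. It is therefore parametrized by small $w\in\mathcal T$, with $(u_--u_L,u_+-u_R)=w+o(|w|)$ and $\sigma'-\sigma=O(|w|)$. By Taylor's formula,
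\begin{equation}\label{eq:Dlarge}
D_a=\tfrac12\big(P_R(w_+)-aP_L(w_-)\big)+o(|w|^2).
\end{equation}
Together with Lemma \ref{lem:nec}, this shows that (ii) implies \eqref{eq:def}.

Now assume \eqref{eq:def}. Choose $M$ so large that
\[
D_a(u_L,u_L,\sigma+M)\le-2,\qquad D_a(u_R,u_R,\sigma-M)\le-2 .
\]
Apply Lemma \ref{lem:LV}(c) with $\mathsf v=\sigma+M$ on $\overline{B_\epsilon(u_L)}$ and $\mathsf v=\sigma-M$ on $\overline{B_\epsilon(u_R)}$, where $\epsilon$ is small. If both traces lie in the same ball, then $\dot h$ is the corresponding value of $\mathsf v$, and $D_a\le-1$. If $u_-$ is near $u_L$ and $u_+$ is near $u_R$, then $\dot h$ is near $\sigma$ and \eqref{eq:Dlarge} applies. If $u_-$ is near $u_R$ and $u_+$ is near $u_L$, the entropy production is close to $-\mathcal E>0$, which Lemma \ref{lem:LV}(a) excludes. Hence $D_a\le-\kappa(|u_--u_L|^2+|u_+-u_R|^2)$ a.e.\ for some $\kappa>0$, and Lemma \ref{lem:LV}(b) gives (ii).
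\end{proof}

\section{A system for which the condition degenerates}\label{sec:system}
We build the system of Theorem \ref{thm:nonunique} in three steps. The auxiliary notation of the last two sections is independent of that above.

\textbf{Step 1: waves and mirrors.}
Choose $\rho_1,\dots,\rho_{13}>3$, algebraically independent over $\mathbb Q$. Put $\rho_-=3$ and $\mathcal I=\{-,1,\dots,13\}$. Define speeds
\[
c_+=1,\qquad c_l=\frac2{1-\rho_l}\quad(l\in\mathcal I),
\]
so that $c_-=-1$ and $c_1,\dots,c_{13}\in(-1,0)$. On $\R^{15}$, with basis $e_+,e_-,e_1,\dots,e_{13}$, let $\Lambda$ be the diagonal matrix of these speeds, and let
\[
A_1=\sum_{l\in\mathcal I}(e_+e_l^t-e_le_+^t),\qquad A_2=e_+e_-^t-e_-e_+^t .
\]
With $\varsigma_1=2$ and $\varsigma_2=-2$, set $M_j=\Lambda-\varsigma_jI$ and $T_j(m)=\exp(mA_jM_j^{-1})$. Since $A_j$ is antisymmetric, $T_jM_jT_j^t=M_j$. Writing $T_j=T_j(m_j)$, define
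\[
K=I+\sum_{j=1}^2(T_jT_j^t-I),\qquad L=\Lambda+\sum_{j=1}^2\varsigma_j(T_jT_j^t-I).
\]
Let $d_l=-2-l$ for $1\le l\le12$. For $y=(m_1,m_2,v,\pi)\in\R^2\times\R^{15}\times\R^{12}$ consider
\begin{equation}\label{eq:bulk}
\partial_tm_j+\varsigma_j\partial_xm_j=0,\qquad
\partial_t(Kv)+\partial_x(Lv)=0,\qquad
\partial_t\pi_l+d_l\partial_x\pi_l=0 .
\end{equation}
We write this as $U(y)_t+F(y)_x=0$, and we put $W=Lv$. At $y=0$ we have $U'=I$, and the $29$ speeds are distinct and nonzero; $27$ of them are negative. Smooth solutions satisfy $K_t+L_x=0$. Therefore they satisfy $\partial_t\eta_0+\partial_xq_0=0$, where
\[
\eta_0=\tfrac12\big(m_1^2+m_2^2+v^tKv+|\pi|^2\big),\qquad
q_0=m_1^2-m_2^2+\tfrac12v^tLv+\tfrac12\sum_ld_l\pi_l^2 .
\]

Suppose that only one of $m_1,m_2$, say $m_j$, is nonzero. Then $K=T_jT_j^t$ and $L=T_j\Lambda T_j^t$. In the variable $z=T_j^tv$ we have $Kv=T_jz$ and $W=T_j\Lambda z$, and the equation for $v$ becomes
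\begin{equation}\label{eq:z}
z_t+\Lambda z_x+(\partial_xm_j)A_jz=0 .
\end{equation}
Note that the speeds in \eqref{eq:z} do not depend on $m_j$. The range of $T_1-I$ lies in the span of $e_+$ and $\sum_{l\in\mathcal I}e_l$. So when $j=1$,
\begin{equation}\label{eq:immune}
W_l-W_{13}=c_lz_l-c_{13}z_{13}\qquad(1\le l\le12).
\end{equation}
When $j=2$, the components $z_1,\dots,z_{13}$ are freely transported and $W_l=c_lz_l$ for $1\le l\le13$.

\textbf{Step 2: other conservation forms.}
For $1\le j\le4$ let
\[
\Gamma_j(\pi)=\pi_{3j-2}+\pi_{3j-1}^2-\pi_{3j}^2 .
\]
Define $G(y)\in\R^{29}$, with components labelled like those of $y$, by
\begin{gather*}
G_{m_1}=\Gamma_1,\qquad G_{m_2}=\Gamma_2,\qquad G_{v_+}=W_++\Gamma_3,\qquad G_{v_-}=-W_-+\Gamma_4,\\
G_{v_l}=0\quad(1\le l\le13),\qquad G_{\pi_l}=-d_l(W_l-W_{13})\quad(1\le l\le12).
\end{gather*}
Each component of $W$ is the flux of a component of $Kv$, and a function $\phi(\pi_l)$ is the flux of $\phi(\pi_l)/d_l$. So there is a smooth $\Theta(y)$ with $\Theta(0)=0$ such that $\Theta_t+G_x=0$ for smooth solutions of \eqref{eq:bulk}. For small $\theta$ put
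\[
U^\theta=U+\theta\Theta,\qquad F^\theta=F+\theta G .
\]
Near $y=0$, the system $U^\theta_t+F^\theta_x=0$ has the same smooth solutions as \eqref{eq:bulk} and the same entropy pair $(\eta_0,q_0)$. Only its jump conditions differ.

Define the entropy variable $\xi$ by $d\eta_0=\xi\cdot dU^\theta$, at fixed $\theta$. Then $dq_0=\xi\cdot dF^\theta$. At $(y,\theta)=0$ we have $\partial\xi/\partial y=I$, so $(\xi,\theta)$ are local coordinates. The Godunov potentials \cite{God}
\[
\psi^0_\theta(\xi)=\xi\cdot U^\theta-\eta_0,\qquad\psi^1_\theta(\xi)=\xi\cdot F^\theta-q_0
\]
are smooth in $(\xi,\theta)$, and satisfy $\nabla_\xi\psi_\theta^0=U^\theta$ and $\nabla_\xi\psi^1_\theta=F^\theta$.

\textbf{Step 3: adding a genuinely nonlinear field.}
Let $\theta(b)=e^{-1/b}\sin^2(1/b)$ for $b>0$, and $\theta(b)=0$ for $b\le0$. This function is smooth and flat at $0$. It has critical points $\beta_k\downarrow0$ with $\theta(\beta_k)>0$. Define
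\[
Z(b,\xi)=b\,\psi^0_{\theta(b)}(\xi)-\psi^1_{\theta(b)}(\xi),\qquad\Psi^0=\partial_bZ,\qquad\Psi^1=b\,\partial_bZ-Z .
\]
Then $\partial_b\Psi^1=b\,\partial_b\Psi^0$. Also $\Psi^0=\psi^0_{\theta(b)}$ and $\Psi^1=\psi^1_{\theta(b)}$ wherever $\theta'(b)=0$. Our system is
\begin{equation}\label{eq:full}
b_t+(b^2/2)_x=0,\qquad\partial_t\nabla_\xi\Psi^0+\partial_x\nabla_\xi\Psi^1=0,
\end{equation}
with conserved variable $u=(b,\nabla_\xi\Psi^0)\in\R^{30}$. Put
\[
\eta=\tfrac12b^2+\xi\cdot\nabla_\xi\Psi^0-\Psi^0,\qquad q=\tfrac13b^3+\xi\cdot\nabla_\xi\Psi^1-\Psi^1 .
\]
Smooth solutions satisfy $\eta_t+q_x=-\partial_b\Psi^0\,(b_t+bb_x)=0$, so this is an entropy pair.

Replacing $\theta(b)$ by $0$ gives the \emph{product system}, which consists of Burgers' equation and \eqref{eq:bulk}, uncoupled. Since $\theta$ is flat, the two systems have the same Taylor series at the origin. In particular, on a small ball $u$ is a coordinate, $\nabla^2\eta>0$, and \eqref{eq:full} is strictly hyperbolic.

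The first row of the Jacobian of the flux is $(b,0,\dots,0)$. So $\lambda_{28}=b$, with left eigenvector $db$, and this family is genuinely nonlinear. Moreover $V=\ker db$ and $Q$ is a multiple of $(db)^2$. Hence $Q=0$ on $V$ at every state.

\begin{proof}[Proof of Theorem \ref{thm:nonunique}(b)]
In the product system, a discontinuity near $0$ with speed near $0$ has no jump in $U$, because the speeds of \eqref{eq:bulk} are nonzero. Take the shift of Lemma \ref{lem:LV}(c) with $\mathsf v=b$. The terms involving $U$ then cancel in $D_1$, and what remains is \eqref{eq:burgers}, which is nonpositive.
\end{proof}

\section{Application to non-uniqueness}
Fix $\beta=\beta_k$ with $k$ large, and put $\vartheta=\theta(\beta)\in(0,1)$. The states $u_L=(\beta,0)$ and $u_R=(-\beta,0)$ form a stationary entropic Lax shock of \eqref{eq:full}. We look for solutions of the form
\begin{equation}\label{eq:ansatz}
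u=(\beta,U^\vartheta(y))\quad\text{for }x<0,\qquad u=(-\beta,U(y))\quad\text{for }x>0 .
\end{equation}
It suffices that $y$ be a smooth solution of \eqref{eq:bulk} on each side, or a uniform limit of such solutions, and that its traces $y^L,y^R$ at $x=0$ satisfy
\begin{equation}\label{eq:RH}
F(y^R)=F^\vartheta(y^L).
\end{equation}
From now on $0\le t\le1$, and $\norm\cdot$ is the supremum norm. A \emph{signal} is a function in $C^\infty([0,1])$ that vanishes near $t=0$; we extend it by zero to $t<0$.

\subsection{Reflection by a weak mirror}
Given signals $\mathsf m$ and $o$, consider \eqref{eq:z} with $j=1$ and $m_1=\mathsf m(t-x/2)$ on $x>0$:
\begin{equation}\label{eq:half}
\begin{gathered}
(\partial_t+\partial_x)z_+=-(\partial_xm_1)\sum_{l\in\mathcal I}z_l,\qquad(\partial_t+c_l\partial_x)z_l=(\partial_xm_1)z_+,\\
z(0,x)=0,\qquad z_+(t,0)=o(t).
\end{gathered}
\end{equation}
This linear problem has a unique smooth solution. It is supported in $x\le t$, and its traces at $x=0$ are signals. We will show that an arbitrarily small change of $\mathsf m$ reflects a fast oscillation in $o$ into any chosen family. We begin with the envelope equations.

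\begin{lemma}\label{lem:env}
Let $c<0$ and let $\alpha$ be a signal. For $\gamma>0$ let $(g,\tilde g)$ solve
\[
g_t+g_x=-\gamma\tilde g,\qquad\tilde g_t+c\tilde g_x=\gamma g\qquad(x>0)
\]
with zero initial data and $g(t,0)=\alpha(t)$. Put $r_0=|c|^{-1/2}$. Then
\[
\norm{(g,\tilde g)-\alpha(t)e^{-\gamma r_0x}(1,r_0)}\to0\qquad\text{as }\gamma\to\infty .
\]
\end{lemma}
\begin{proof}
Extend $\alpha$ to an element of $C_c^\infty(0,\infty)$. The energy estimates for $(g,\tilde g)$ and its time derivative bound the solution in $H^1(0,\infty)$, uniformly in $t$. So for $\operatorname{Re}p=1$ its Laplace transform in $t$ is a decaying solution of
\[
\frac{d}{dx}\begin{pmatrix}\phi\\\tilde\phi\end{pmatrix}=\mathcal M\begin{pmatrix}\phi\\\tilde\phi\end{pmatrix},\qquad
\mathcal M=\begin{pmatrix}-p&-\gamma\\\gamma/c&-p/c\end{pmatrix}.
\]
Every solution of this equation satisfies $(|\phi|^2+c|\tilde\phi|^2)'=-2(|\phi|^2+|\tilde\phi|^2)$. Hence $\mathcal M$ has no imaginary eigenvalue for any $\gamma\ge0$. By continuity from $\gamma=0$, it has exactly one eigenvalue $-k$ with negative real part. Integrating the same identity shows that the eigenvector can be written $(1,r)$ with $|r|\le r_0$. The transform is therefore $\hat\alpha(p)e^{-kx}(1,r)$.

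For fixed $p$, the matrix $\mathcal M/\gamma$ converges as $\gamma\to\infty$ to one with eigenvalues $\pm r_0$. This gives $k/\gamma\to r_0$ and $r\to r_0$, so $\sup_{x\ge0}|e^{-kx}-e^{-\gamma r_0x}|\to0$. Since $\hat\alpha$ is integrable on $\operatorname{Re}p=1$, the claim follows by dominated convergence in the inversion formula.
\end{proof}

Let $\Omega$ be the set of positive rational multiples of monomials in $\rho_1,\dots,\rho_{13}$. By algebraic independence and unique factorization of polynomials, for $\omega,\omega'\in\Omega$ and $l,l'\in\mathcal I$,
\begin{equation}\label{eq:nonres}
\omega(1+1/\rho_l)=\omega'(1+1/\rho_{l'})\quad\Longrightarrow\quad l=l'\text{ and }\omega=\omega' .
\end{equation}

\begin{lemma}\label{lem:mirror}
Let $z$ solve \eqref{eq:half} with data $\mathsf m,o$. Let finitely many distinct $\omega_k\in\Omega$, indices $l_k\in\mathcal I$ and signals $\alpha_k$ be given, and let $\delta>0$. For every sufficiently large $N$ there is a signal $\mathsf m'$ with $\norm{\mathsf m'-\mathsf m}\le\delta$ such that the solution $z'$ with data $\mathsf m'$ and $o+\sum_k\alpha_k\cos(N\omega_kt)$ satisfies
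\[
\norm{z'-z}\le K_1\sum_k\norm{\alpha_k}+\delta
\]
and, for every $l\in\mathcal I$ and every $t$,
\[
\Big|z_l'(t,0)-z_l(t,0)-|c_l|^{-1/2}\sum_{k:\,l_k=l}\alpha_k(t)\cos(N\omega_kt/\rho_l)\Big|\le\delta .
\]
The constant $K_1$ depends only on the speeds.
\end{lemma}
\begin{proof}
Let $(g_k,\tilde g_k)$ be the solution in Lemma \ref{lem:env} with $c=c_{l_k}$ and $\alpha=\alpha_k$. Fix $\gamma$ so large that the errors in that lemma have sum at most $\delta/2$. Choose $\tau_1\in(0,1)$ such that all $\alpha_k$ vanish on $[0,\tau_1]$, and a signal $\chi$ equal to $1$ on $[\tau_1,1]$. Define
\begin{gather*}
\nu_k=\omega_k(1+1/\rho_{l_k}),\qquad\phi=t-x/2,\qquad\varphi_k=\omega_k(t-x),\\
\tilde\varphi_k=\varphi_k-\nu_k\phi=-\frac{\omega_k}{\rho_{l_k}}\Big(t-\frac x{c_{l_k}}\Big).
\end{gather*}
The envelopes are supported in $t-x\ge\tau_1$, where $\chi(\phi)=1$. Put
\[
\mathsf m'(\tau)=\mathsf m(\tau)-4\gamma\sum_k\int_0^\tau\chi(\tau')\cos(N\nu_k\tau')\,d\tau' .
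\]
Then $\norm{\mathsf m'-\mathsf m}=O(1/N)$, while
\[
\partial_xm_1'=\partial_xm_1+2\gamma\chi(\phi)\sum_k\cos(N\nu_k\phi)
\]
is bounded independently of $N$. Our approximation to $z'$ is
\[
z^{\rm app}=z+\sum_k\big(g_k\cos(N\varphi_k)\,e_++\tilde g_k\cos(N\tilde\varphi_k)\,e_{l_k}\big).
\]
It has the correct initial and boundary data.

Insert $z^{\rm app}$ into \eqref{eq:half} with coefficient $\partial_xm_1'$. No positive power of $N$ appears, because $\varphi_k$ and $\tilde\varphi_k$ are constant along the corresponding characteristics. The residual is a finite sum of terms $B(t,x)\cos(N\Phi)$, with $B$ smooth, compactly supported and independent of $N$, and with $\Phi$ linear. Call such a term in the equation with speed $c$ \emph{resonant} if $(\partial_t+c\partial_x)\Phi=0$.

The products of the new part of the mirror with $z$ are not resonant, since $2$ is not one of the speeds. The products of $\partial_xm_1$ with the new waves are not resonant, since $c_l\ne1$. For the products of two new terms we compute
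\begin{align*}
(\partial_t+c_l\partial_x)(\varphi_k\pm\nu_{k'}\phi)&=(1-c_l/2)\big(\omega_k(1+1/\rho_l)\pm\nu_{k'}\big),\\
(\partial_t+\partial_x)(\tilde\varphi_k\pm\nu_{k'}\phi)&=\tfrac12(-\nu_k\pm\nu_{k'}).
\end{align*}
By \eqref{eq:nonres}, the only resonant products are $\gamma g_k\cos(N\tilde\varphi_k)$ in the equation for $z_{l_k}$, and $-\gamma\tilde g_k\cos(N\varphi_k)$ in the equation for $z_+$. By the envelope equations, these cancel the terms coming from the derivatives of $\tilde g_k$ and $g_k$.

All remaining terms are nonresonant. An integration by parts shows that their integrals along characteristic segments are $O(1/N)$, uniformly. Integrate the equation for $z'-z^{\rm app}$ along characteristics and apply Gronwall's lemma. Since $\partial_xm_1'$ is bounded independently of $N$, we get $\norm{z'-z^{\rm app}}=O(1/N)$. Both estimates now follow from Lemma \ref{lem:env}.
\end{proof}

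On $x<0$ we use \eqref{eq:z} with $j=2$ and $m_2=\mathsf m(t+x/2)$. After changing $x$ to $-x$ and exchanging $z_+$ with $z_-$, the equations for this pair become \eqref{eq:half} with $\mathcal I=\{-\}$. So Lemma \ref{lem:mirror} also holds on the left. There, a term $\alpha\cos(N\omega t)$ in the boundary value of $z_-$ returns as $\alpha\cos(N\omega t/3)$ in the trace of $z_+$.

\subsection{Subsolutions}
Four signals $\mathsf m=(\mathsf m_1,\mathsf m_2)$ and $o=(o_1,o_2)$ determine a function $y$, which we call a \emph{subsolution}, as follows. All initial data are zero.

On $x>0$ we take $m_1=\mathsf m_1(t-x/2)$, $m_2=0$ and $\pi=0$, and $z=T_1^tv$ solves \eqref{eq:z} with $z_+^R=o_1$.

On $x<0$ we take $m_1=0$ and $m_2=\mathsf m_2(t+x/2)$, and $z=T_2^tv$ solves \eqref{eq:z} with $z_-^L=o_2$. The components $z_1,\dots,z_{13}$ and $\pi$ are transported to the left from the boundary values
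\begin{equation}\label{eq:sensor}
c_lz_l^L=W_l^R,\qquad\pi_l^L=\vartheta(W_l^R-W_{13}^R)=\vartheta(c_lz_l^R-c_{13}z_{13}^R).
\end{equation}
The last equality is \eqref{eq:immune}.

A subsolution is a smooth solution of \eqref{eq:bulk} on each side, supported in $|x|\le14t$. By \eqref{eq:sensor}, all but four of the conditions \eqref{eq:RH} hold. The \emph{defect} in those four is the vector of signals
\[
\mathcal D=(2\mathsf m_1,\ 2\mathsf m_2,\ \mathcal L_1,\ \mathcal L_2)-\vartheta\,\Gamma(\pi^L),
\]
where
\[
\mathcal L=\big(W_+^R-(1+\vartheta)W_+^L,\ \ W_-^R-(1-\vartheta)W_-^L\big).
\]
The vector $\mathcal L$ is linear in the traces
\[
o=(z_+^R,z_-^L),\qquad\iota=(z_-^R,z_+^L),\qquad\zeta=(z_1^R,\dots,z_{13}^R),
\]
with coefficients that are smooth functions of $\mathsf m$. At $\mathsf m=0$ it equals $(o_1-(1+\vartheta)\iota_2,\ (1-\vartheta)o_2-\iota_1)$. So for small $\mathsf m$ there are smooth matrices $H,S,S'$ such that
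\begin{equation}\label{eq:L}
\mathcal L=H(\mathsf m)\big(S(\mathsf m)o+S'(\mathsf m)\zeta-\iota\big),\qquad
S(0)=\begin{pmatrix}0&1-\vartheta\\(1+\vartheta)^{-1}&0\end{pmatrix}.
\end{equation}
Fix $\delta_0\in(0,1)$ and $\varrho<1$ such that \eqref{eq:L} holds, with operator norm $|S(\mathsf m)|\le\varrho$, for $|\mathsf m|\le2\delta_0$. This inequality expresses the gain of a wave crossing the shock.

\begin{prop}\label{prop:step}
There is $K_0\ge1$, depending only on $\beta$, with the following property. Let $y$ be a subsolution with $\norm y\le\delta_0$ and $\norm{\mathcal D}\le\mu^2$, where $0<\mu\le1$. For every $\delta>0$ there is a subsolution $y'$ with
\[
\norm{\mathcal D'}\le\delta,\qquad\norm{y'-y}\le K_0\mu,\qquad\norm{\pi'-\pi}\ge\mu/2 .
\]
\end{prop}
\begin{proof}
Implicit constants depend only on $\beta$. A \emph{train} is a formal finite sum $\sum_{\omega\in\Omega}\alpha_\omega(t)\cos(N\omega t)$, where the $\alpha_\omega$ are scalar or vector signals independent of $N$. Its \emph{size} is $\sum_\omega\norm{\alpha_\omega}$. Let $R_\rho$ be the operation that multiplies every $\omega$ in a train by $\rho$.

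\textbf{Step 1: the desired change of $\pi^L$.}
Choose a signal $0\le\chi\le1$ equal to $1$ on $[\frac12,1]$ and on the support of $\mathcal D$. For $1\le j\le4$ put
\[
a_j^\pm=\mu\chi\pm\frac{\mathcal D_j}{2\vartheta\mu},\qquad\text{so that}\qquad(a_j^+)^2-(a_j^-)^2=\frac{2\mathcal D_j}\vartheta .
\]
Define a train $p$ with values in $\R^{12}$, of size $O(\mu)$, by
\begin{gather*}
p_{3j-1}=a_j^+\cos Nt,\qquad p_{3j}=a_j^-\cos Nt,\\
p_{3j-2}=-2\big(\pi^L_{3j-1}a_j^+-\pi^L_{3j}a_j^-\big)\cos Nt-\frac{\mathcal D_j}\vartheta\cos2Nt .
\end{gather*}
Expanding the squares gives the exact identity
\begin{equation}\label{eq:nash}
\vartheta\,\Gamma(\pi^L+p)=\vartheta\,\Gamma(\pi^L)+\mathcal D .
\end{equation}
It remains to add $p$ to $\pi^L$ while leaving $\mathsf m$ and $\mathcal L$ almost unchanged.

\textbf{Step 2: the amplifier.}
In view of \eqref{eq:sensor}, put $\zeta^*_l=p_l/(\vartheta c_l)$ for $l\le12$, and $\zeta^*_{13}=0$. With $S$ and $S'$ evaluated at $\mathsf m(t)$, define trains with values in $\R^2$ by
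\begin{gather*}
o^0=\Big(\sum_{l=1}^{12}|c_l|^{1/2}R_{\rho_l}\zeta_l^*,\ 0\Big),\qquad\iota^0=So^0+S'\zeta^*,\\
o^{k+1}=R_3\iota^k,\qquad\iota^{k+1}=So^{k+1}.
\end{gather*}
The sizes of $o^k$ and $\iota^k$ are $O(\varrho^k\mu)$. The frequencies of $o^0$ are $\rho_l$ and $2\rho_l$. For $k\ge1$, those of $o^k$ are $3^k$, $2\cdot3^k$, $3^k\rho_l$ and $2\cdot3^k\rho_l$. All these elements of $\Omega$ are distinct.

Fix $k_0\ge1$ and $0<\delta'<\delta_0$, and add $\sum_{k=0}^{k_0}o^k$ to the boundary data $o$. Apply Lemma \ref{lem:mirror} on both sides, with tolerance $\delta'$ and the same large $N$. On the right, we reflect the frequencies $\rho_l,2\rho_l$ into the family $l$, and all other frequencies into the family $-$. We obtain a subsolution $y'$ with $\norm{\mathsf m'-\mathsf m}=O(\delta')$, whose traces are
\[
o'=o+\sum_{k=0}^{k_0}o^k,\qquad\iota'=\iota+\sum_{k=0}^{k_0-1}\iota^k+O(\delta'),\qquad\zeta'=\zeta+\zeta^*+O(\delta').
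\]

\textbf{Step 3: estimates.}
By construction,
\[
S\sum_{k=0}^{k_0}o^k+S'\zeta^*-\sum_{k=0}^{k_0-1}\iota^k=\iota^{k_0}.
\]
All traces are $O(1)$, so \eqref{eq:L} gives $\mathcal L'=\mathcal L+O(\varrho^{k_0}+\delta')$. By \eqref{eq:sensor} we have $(\pi')^L=\pi^L+p+O(\delta')$. Hence \eqref{eq:nash} gives $\mathcal D'=O(\varrho^{k_0}+\delta')$, which is at most $\delta$ when $k_0$ is large and $\delta'$ is small.

The sizes of the $o^k$ have sum $O(\mu)$. So Lemma \ref{lem:mirror} and \eqref{eq:sensor} give $\norm{y'-y}=O(\mu+\delta')$, with a constant independent of $k_0$. Finally, $p_2+p_3=2\mu\chi\cos Nt$, so $\norm p\ge\mu$ for large $N$. Taking $\delta'$ small compared with $\mu$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}(a)]
Let $0<\mu_0\le\delta_0/(2K_0)$ and $\mu_k=\mu_0(8K_0)^{-k}$. Start from $y^0=0$, whose defect is zero. Obtain $y^{k+1}$ from $y^k$ by Proposition \ref{prop:step} with $\mu=\mu_k$ and $\delta=\mu_{k+1}^2$. The induction continues because $\norm{y^k}\le2K_0\mu_0\le\delta_0$ for all $k$.

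On each closed half-strip, $y^k$ converges uniformly to a continuous function $y$. This limit vanishes at $t=0$, satisfies \eqref{eq:RH}, and has $\norm y\le2K_0\mu_0$. It is not zero, since
\[
\norm\pi\ge\frac{\mu_0}2-\sum_{k\ge1}K_0\mu_k\ge\frac{\mu_0}2-\frac{\mu_0}7>0 .
\]

Define $u$ by \eqref{eq:ansatz}. On each side of $x=0$ it is a uniform limit of smooth solutions of \eqref{eq:full}. So there it is a weak solution, and \eqref{eq:ent} holds with equality. On $x=0$ the Rankine--Hugoniot conditions are \eqref{eq:RH}, and the entropy production is
\[
-\tfrac23\beta^3+q_0(y^R)-q_0(y^L),
\]
which is negative when $\mu_0$ is small. Thus $u$ is an entropy solution with initial datum $\bar u$. It has strong traces along every Lipschitz curve, since it is continuous up to the boundary on each side of $x=0$.

Finally, $\norm{u-\bar u}=O(\mu_0)$ is as small as we please. The last $29$ components of $u$ do not all vanish on some open set, whereas they vanish identically for every translate of $\bar u$.
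\end{proof}

\end{document}
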